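# Holomorphic foliations and submersions on complex ball quotients of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quotient of the complex unit ball of finite volume, compact or not, carries no nonsingular holomorphic foliation of dimension $\ge 2$ and codimension $\ge 3$, and we bound the dimension of the singular set from below. Hence, for $3\le m\le n-2$, no holomorphic submersion from $B^n$ into any $m$-dimensional complex manifold is equivariant with respect to a lattice. In the whole range $2\le m<n$ we obtain the same conclusion for Lipschitz maps into Kähler manifolds of bounded curvature, in particular for all maps into bounded symmetric domains. These results extend the theorems of Koziarz and Mok, where the target is a ball. Two examples show that neither $m\ge2$ nor the Lipschitz condition can be removed: there is a holomorphic submersion from a 2-ball quotient of finite volume to a compact Riemann surface of genus 3, and one from a 3-ball quotient of finite volume to a projective surface.

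Let $\Gamma\subset\operatorname{Aut}(B^n)$ be a lattice and let $n>m\ge1$. Koziarz and Mok [KM, Theorems 1 and 1′] proved that no holomorphic submersion $B^n\to B^m$ is equivariant with respect to a representation of $\Gamma$, provided that $\Gamma$ is cocompact or $m\ge 2$. Regular fibrations of compact 2-ball quotients had been excluded by Liu [Liu], and nonsingular foliations of compact surfaces classified by Brunella [Br]. The proof in [KM] adapts an identity of Feder [Fe] on Chern classes. It requires the total Chern class of the target to have the form $(1+\beta)^{m+1}$, and the question of other targets is raised there. For non-uniform lattices and $m=1$, the counterexamples given there have $n=1$.

This article is mainly concerned with non-uniform lattices. Theorem 1 dispenses with the target altogether, replacing the submersion by an arbitrary foliation of dimension $p\ge2$ and codimension $q\ge3$. Theorem 2 covers the full range $2\le m<n$ of [KM] for a large class of targets. Theorem 3 gives the two examples. In particular, Theorem 1′ of [KM] does not extend to $(n,m)=(2,1)$, and for $(n,m)=(3,2)$ it does not extend to arbitrary targets.

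A noncompact quotient has no cohomology in top degree, so the obstruction must be found in lower degree. We deduce from Bott's vanishing theorem that a product of two Chern classes of the twisted cotangent bundle of the leaves vanishes against a power of the Kähler class. This product is represented by a weakly positive form. The Zariski density of $\Gamma$ prevents that form from being identically zero.

The classification is not complete. For non-uniform lattices we do not decide whether nonsingular foliations exist when $p=1$ and $n\ge4$, or when $p\ge2$ and $q\le2$.

## §1 Nonexistence of holomorphic foliations invariant under a lattice

A *holomorphic foliation* $\mathcal F$ of dimension $p$ and codimension $q=n-p$ on $B^n$ is given by an involutive coherent subsheaf $T_{\mathcal F}\subset T_{B^n}$ of rank $p$ with torsion-free quotient $N$. Its singular set $\operatorname{Sing}(\mathcal F)$ is the locus where $N$ is not locally free. We always assume $p,q\ge1$.

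**Theorem 1.** *Let $\Gamma\subset\operatorname{Aut}(B^n)$ be a lattice and let $\mathcal F$ be a $\Gamma$-invariant holomorphic foliation of dimension $p\ge2$ and codimension $q\ge3$. Then $\operatorname{Sing}(\mathcal F)$ is nonempty, and*
$$\dim\operatorname{Sing}(\mathcal F)\ \ge\ \min\Big(p-1,\Big\lfloor\frac{q-1}2\Big\rfloor\Big).$$
*If $\Gamma$ is cocompact, the same holds for all $p,q\ge1$.*

The level sets of an equivariant submersion form an invariant nonsingular foliation, which gives

**Corollary 1.** *Let $\Gamma\subset\operatorname{Aut}(B^n)$ be a lattice acting holomorphically on a complex manifold $M$ of dimension $m$, with $1\le m<n$. If $3\le m\le n-2$, or if $\Gamma$ is cocompact, there is no equivariant holomorphic submersion $B^n\to M$.*

Let $V=\mathbb C^{n+1}$ carry a Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(n,1)$, and regard $B^n$ as the set of negative lines. If $\ell$ is the tautological line bundle, then $T_{B^n}=\operatorname{Hom}(\ell,V/\ell)$. With $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, the first Chern form of $\ell$ is the invariant Kähler form $\omega=-dd^c\log(1-\|z\|^2)$.

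By Selberg's lemma we may pass to a subgroup of finite index and assume that $\Gamma$ is a torsion-free subgroup of $\mathrm{SU}(n,1)$. Put
$$X=B^n/\Gamma,\qquad S=\operatorname{Sing}(\mathcal F)/\Gamma,\qquad U=X-S.$$
Then $\ell$ descends to $X$, and $V$ defines a flat bundle on $X$. Over $U$ the foliation determines a holomorphic subbundle $W$ of rank $p+1$, with
$$\ell\subset W\subset V,\qquad W/\ell=T_{\mathcal F}\otimes\ell,\qquad V/W=N\otimes\ell .$$
We shall work with the bundle $E=(W/\ell)^*$, of rank $p$.

**Proposition 1.** *If $1\le r\le p$ and $2r-1\le q$, then*
$$c_p(E)\,c_r(E)\,[\omega]^{q-2r+1}=0\quad\text{in }H^{2(n-r+1)}(U,\mathbb R).$$

*Proof.* Let $R\subset H^*(U,\mathbb R)$ be the subalgebra generated by the Chern classes of $N$, and let $R_j$ be its part of degree $2j$. Bott's vanishing theorem for nonsingular holomorphic foliations ([Bot], [BB]), which needs no compactness, states that $R_j=0$ for $j>q$.

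Write $\alpha=[\omega]$. Let $x_1,\dots,x_q$ be the Chern roots of $N$, and let $h_k$ be the complete symmetric polynomial of degree $k$. Since $c(V)=1$, we have $c(E^*)\,c(\ell)\,c(N\otimes\ell)=1$. Therefore
$$c_k(E)=h_k(\alpha,\alpha+x_1,\dots,\alpha+x_q)=\sum_{j=0}^k\binom{q+k}{k-j}h_j(x)\,\alpha^{k-j}.$$
Set
$$e_k=\frac{q!}{(q+k)!}\,c_k(E),\qquad a_j=\frac{q!}{(q+j)!}\,h_j(x)\in R_j .$$
As $E$ has rank $p$, the preceding formulas amount to the identity of formal power series
$$1+e_1z+\dots+e_pz^p=\exp(\alpha z)\,(1+a_1z+a_2z^2+\cdots).\tag{1}$$
The proposition now follows from the next lemma, which takes the place of Feder's identity. $\square$

**Lemma 1.** *Identity (1), with $a_j\in R_j$ and $R_j=0$ for $j>q$, implies $e_pe_r\alpha^{q-2r+1}=0$.*

*Proof.* Regard $e_1,\dots,e_p$ as the elementary symmetric functions of formal variables $\rho_1,\dots,\rho_p$, and put $\pi_k=\sum_i\rho_i^k$. Taking logarithms in (1) gives
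$$\sum_{k\ge1}\frac{(-1)^{k-1}}k\,\pi_kz^k=\alpha z+\log(1+a_1z+\cdots).$$
Thus $\pi_k\in R_k$ for $k\ge2$, and $\alpha=e_1-a_1$. Our class is therefore a linear combination of products $e_pe_re_1^ia_1^j$ of total degree $n-r+1$.

In every monomial $\rho_1^{\mu_1}\cdots\rho_p^{\mu_p}$ of $e_pe_re_1^i$, all exponents are positive and at least $r$ of them are $\ge2$. By inclusion–exclusion, the symmetrization of this monomial is a linear combination of the products $\prod_B\pi_{\mu(B)}$. Here $B$ runs over the blocks of a partition of $\{1,\dots,p\}$, and $\mu(B)=\sum_{k\in B}\mu_k$. Such a product contains at most $p-r$ factors $\pi_1$.

Our class is consequently a sum of terms $\pi_1^ky$ with $k\le p-r$ and $y\in R_{n-r+1-k}$. Since $n-r+1-k\ge q+1$, every $y$ is zero. $\square$

## §2 Positivity of Chern forms and proof of Theorem 1

We use the index ranges $1\le i,j\le p$, $\ 0\le a,b\le p$ and $p<\nu\le n$. Locally on $U$ choose a smooth orthogonal frame $f_0,\dots,f_n$ of $V$ such that $f_0$ spans $\ell$, the $f_a$ span $W$, $\langle f_0,f_0\rangle=-1$, and the other vectors have norm 1. Write $df_k=\sum_l f_l\,\varphi^l_k$, so that $d\varphi=-\varphi\wedge\varphi$, and set
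$$\theta^k=\varphi^k_0\quad(1\le k\le n),\qquad \sigma_a^\nu=\varphi_a^\nu .$$
These are $(1,0)$-forms because $\ell$ and $W$ are holomorphic. We have
$$\varphi^0_k=\bar\theta^k,\qquad \varphi^i_\nu=-\bar\sigma_i^\nu,\qquad \omega=\tfrac{\sqrt{-1}}{2\pi}\sum_k\theta^k\wedge\bar\theta^k .$$
The orthogonal complement $T_{\mathcal F}^\perp$ is defined by $\theta^1=\dots=\theta^p=0$.

The matrix $(\varphi^j_i)$ is the Chern connection of $W/\ell\cong W\cap\ell^\perp$. By the structure equation, the curvature matrix of its dual $E$ is
$$\Theta_{ij}=\theta^j\wedge\bar\theta^i+\sum_\nu\sigma_i^\nu\wedge\bar\sigma_j^\nu .\tag{2}$$
We denote the corresponding Chern forms by $C_k$, with $C_0=1$.

For $\lambda=(\lambda_\nu)\in\mathbb C^q$ put $\sigma_a^\lambda=\sum_\nu\lambda_\nu\sigma_a^\nu$. For $x\in U$ let $\operatorname{rk}(x)$ be the maximum over $\lambda$ of the rank of the system $\sigma^\lambda_1,\dots,\sigma^\lambda_p$ restricted to $T_{\mathcal F,x}^\perp$.

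A $(k,k)$-form is *weakly positive* if its restriction to every complex $k$-plane is a nonnegative multiple of the volume form. The curvature (2) is the sum of a Nakano and a dual Nakano semipositive tensor. Chern forms of such tensors were studied by Finski [Fi] and Wan [Wan]. We prove what we need from two classical facts, Wick's formula and the nonnegativity of quaternionic determinants.

**Lemma 2.** *For $0\le r\le\min(p,q)$ the form $C_p\wedge C_r$ is weakly positive. Moreover $C_p\wedge C_r\wedge\omega^{q-r}>0$ at every point $x$ with $\operatorname{rk}(x)\ge r$.*

*Proof.* For $u=(u_0,\lambda)\in\mathbb C\times\mathbb C^q$ put
$$\xi_i=\sigma_i^\lambda+u_0\bar\theta^i,\qquad \zeta_i=\overline{\sigma_i^\lambda}-\bar u_0\theta^i,\qquad \psi_i(u)=\tfrac{\sqrt{-1}}{2\pi}\,\xi_i\wedge\zeta_i .$$
Let $\mathbb E$ denote the mean for the standard complex Gaussian measure. The $\xi_i$ are linear in $u$, the $\zeta_j$ are antilinear, and $\mathbb E(\xi_i\wedge\zeta_j)=\Theta_{ij}$. Since 1-forms anticommute, Wick's formula gives
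$$\mathbb E\bigwedge_{i\in I}(\xi_i\wedge\zeta_i)=\det(\Theta_{ij})_{i,j\in I}.\tag{3}$$
With $u$ and $u'$ independent, it follows that
$$C_p\wedge C_r=\sum_{|I|=r}\mathbb E\Big(\bigwedge_{i=1}^p\psi_i(u)\wedge\bigwedge_{i\in I}\psi_i(u')\Big).\tag{4}$$

Restrict an integrand of (4) to a complex $(p+r)$-plane with coordinates $z$. Its $p+r$ pairs of 1-forms become $\xi=A\,dz+\bar B\,d\bar z$ and $\zeta=-B\,dz+\bar A\,d\bar z$, for square matrices $A,B$. The restriction is thus a positive volume form multiplied by
$$\det\begin{pmatrix}A&\bar B\\-B&\bar A\end{pmatrix}.$$
This matrix commutes with the antilinear map $(v,w)\mapsto(-\bar w,\bar v)$, whose square is $-1$. Its nonreal eigenvalues therefore come in conjugate pairs, and its real eigenvalues have even multiplicity. The determinant is nonnegative, which proves weak positivity.

Summing over the coordinate planes of a unitary basis, we see that each integrand of (4) has nonnegative product with $\omega^{q-r}$. Suppose $\operatorname{rk}(x)\ge r$. Choose $\lambda$ and $I$ such that $\theta^1,\dots,\theta^p$ and the $\sigma_i^\lambda$, $i\in I$, are linearly independent at $x$. For $u=(1,0)$ and $u'=(0,\lambda)$ the integrand is a positive multiple of
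$$\bigwedge_{i=1}^p\sqrt{-1}\,\theta^i\wedge\bar\theta^i\ \wedge\ \bigwedge_{i\in I}\sqrt{-1}\,\sigma_i^\lambda\wedge\overline{\sigma_i^\lambda},$$
whose product with $\omega^{q-r}$ is positive. By continuity in $(u,u')$, the mean is positive. $\square$

For an integer $s\ge0$ consider the condition

$(\mathrm H_s)$ *either $s\ge1$ and $\dim S<s$, or $s=0$, $S$ is empty and $X$ is compact.*

An empty $S$ satisfies $(\mathrm H_1)$. The next lemma is the slicing argument of [KM, §2 and §3, Remark 3].

**Lemma 3.** *Assume $(\mathrm H_s)$. Let $\Psi$ be a closed weakly positive $(k,k)$-form on $U$, with $k\le n-s$, such that $\Psi\wedge\omega^{n-k}>0$ at some point $x$. Then $[\Psi][\omega]^{n-s-k}\ne0$ in $H^{2(n-s)}(U,\mathbb R)$.*

*Proof.* For $s=0$, integrate over $X$. Let $s\ge1$. The manifold $X$ is the complement of a finite set in a projective variety $\overline X$; for noncompact $X$ this is the theorem of Baily–Borel [BaB], Siu–Yau [SY] and Mok [Mok]. The set $\overline X-U$ is a countable union of complex manifolds of dimension $<s$. By Sard's theorem, almost every linear subspace $\Lambda$ of codimension $s$ avoids this set and is transverse to $U$. Then $Y=\Lambda\cap\overline X$ is a compact submanifold of $U$ on which $\Psi\wedge\omega^{n-s-k}\ge0$.

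The form $\Psi$ is positive on some $k$-plane $P\subset T_{X,x}$. Choose $\Lambda$ close to a linear subspace which meets $X$ transversally at $x$ and is tangent to $P$. Then $\int_Y\Psi\wedge\omega^{n-s-k}>0$. $\square$

**Proposition 2.** *Assume $(\mathrm H_s)$ with $s\le q-1$. Then $\operatorname{rk}(x)=\min(p,q)$ for some $x\in U$.*

*Proof.* Let $\widetilde U=B^n-\operatorname{Sing}(\mathcal F)$. Consider the connected complex manifold
$$Z=\{(x,\lambda)\in\widetilde U\times V^*:\ \lambda|_{W_x}=0\}.$$
Identify $T_{B^n,x}$ with $V/\ell_x$ by means of the section $(1,x)$ of $\ell$. For $(x,\lambda)\in Z$ define a bilinear form
$$\beta_{x,\lambda}:V\times W_x\to\mathbb C,\qquad \beta_{x,\lambda}(v,w)=\lambda(\partial_v\tilde w),$$
where $\tilde w$ is any local section of $W$ extending $w$. This form depends holomorphically on $(x,\lambda)$. With $\lambda_\nu=\lambda(f_\nu)$ we have $\beta_{x,\lambda}(\cdot,f_a)=\sigma_a^\lambda$.

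We first show that $\beta_{x,\lambda}$ has rank $p+1$ somewhere. By Lemma 2 with $r=0$ and Lemma 3, $c_p(E)[\omega]^{q-s}\ne0$. Since $q-s\ge1$,
$$c_{p+1}(W^*)=-[\omega]\,c_p(E)\ne0 .$$
Up to the signs of its rows, the curvature matrix of the connection $(\varphi^b_a)$ on $W$ has entries $\sum_\nu\sigma_a^\nu\wedge\bar\sigma_b^\nu$. As in (3), its determinant is
$$\pm\,\mathbb E\bigwedge_{a=0}^p\big(\sigma_a^\lambda\wedge\overline{\sigma_a^\lambda}\big).$$
This form cannot vanish identically. Hence $\beta_0:=\beta_{x_0,\lambda_0}$ has rank $p+1$ for some $(x_0,\lambda_0)\in Z$.

We now use polarization. Let $\mathcal P$ be the variety of flags $K\subset H\subset V$ with $\dim K=q$ and $\dim H=n$. On the open subset of $Z\times\mathcal P$ where $W_x\not\subset H$, the inequality
$$\operatorname{rank}\ \beta_{x,\lambda}\big|_{K\times(W_x\cap H)}<\min(p,q)\tag{5}$$
defines a closed analytic set. For fixed $(x,\lambda)$ the condition is algebraic in $(K,H)$.

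The map $y\mapsto(W_y^\perp,\ell_y^\perp)$ from $\widetilde U$ to $\mathcal P$ is antiholomorphic and $\Gamma$-equivariant. If the proposition is false, then (5) holds for this flag whenever $y=x$. A holomorphic function of $(x,\lambda,\bar y)$ which vanishes for $y=x$ vanishes identically. Moreover, the triples with $W_x\not\subset\ell_y^\perp$ form a connected set, being the complement of a proper analytic subset in the variables $(x,\lambda,\bar y)$. So (5) holds for all these triples.

Take $(x,\lambda)=(x_0,\lambda_0)$ and let $y$ run over $\Gamma x_0$. By Borel's density theorem [Bor], $\Gamma$ is Zariski dense in $\mathrm{SL}(V)$, so its orbits in $\mathcal P$ are Zariski dense. Thus $\beta_0$ satisfies (5) for every flag with $W_{x_0}\not\subset H$.

On the other hand, $\beta_0$ embeds $W_{x_0}$ into $V^*$. A general $q$-plane $K$ is complementary to $W_{x_0}$, and the induced map $W_{x_0}\to K^*$ has rank $\min(p+1,q)$. Its restriction to a general hyperplane $W'\subset W_{x_0}$ has rank $\min(p,q)$. The flag $K\subset K\oplus W'$ violates (5), a contradiction. $\square$

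*Proof of Theorem 1.* Put $s=\min(p-1,\lfloor(q-1)/2\rfloor)$ and $r=s+1$. Then $r\le p$ and $2r-1\le q$. Under the hypotheses of the theorem, $s=0$ occurs only when $X$ is compact. So if the conclusion fails, $(\mathrm H_s)$ holds.

By Proposition 2 and Lemma 2, Lemma 3 applies to $\Psi=C_p\wedge C_r$. It gives $c_p(E)c_r(E)[\omega]^{q-2r+1}\neq0$, contradicting Proposition 1. $\square$

## §3 Submersions into Kähler manifolds of dimension at least two

For non-uniform lattices, Corollary 1 omits $m=2$ and $m=n-1$. These values can be included when the map satisfies the conclusion of the Schwarz Lemma.

**Theorem 2.** *Let $n>m\ge2$. Let $(M,\omega_M)$ be an $m$-dimensional Kähler manifold with bounded curvature tensor, on which a lattice $\Gamma\subset\operatorname{Aut}(B^n)$ acts by holomorphic isometries. Then there is no equivariant holomorphic submersion $F:B^n\to M$ such that $F^*\omega_M\le c\,\omega$ for some constant $c$.*

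**Corollary 2.** *Let $M$ be a bounded symmetric domain or a compact Kobayashi hyperbolic Kähler manifold, with $2\le\dim M<n$. Then no holomorphic submersion $B^n\to M$ is equivariant with respect to a lattice.*

*Proof.* In the first case use the Bergman metric. In the second, $\operatorname{Aut}(M)$ is finite and so preserves a Kähler metric. In both cases the curvature is bounded and the metric is dominated by a multiple of the Kobayashi metric. Holomorphic maps do not increase Kobayashi metrics, so Theorem 2 applies. $\square$

By Corollary 1 we may assume in Theorem 2 that $X$ is noncompact. We use the standard description of its ends (see [Go] or [KM, §3]). There is a smooth exhaustion $t\ge0$ of $X$ such that, for some $T_0$, the set $\{t\ge T_0\}$ is a product $\Sigma\times[T_0,\infty)$ with $\Sigma$ compact. On this set $\omega=-dd^ct$, and the metric is a constant multiple of $dt^2+g_t$ with $g_t\le e^{T_0-t}g_{T_0}$. The volume of $\{t\ge T\}$ is $O(e^{-nT})$. A form is called *bounded* if its norm with respect to $\omega$ is bounded.

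**Lemma 4.** *Let $\gamma$ and $\eta$ be bounded closed real $(1,1)$-forms on $X$, with $\eta\ge0$. Let $u$ be a smooth function, bounded above, with $\gamma+dd^cu\ge0$. Then for $1\le k\le n$,*
$$\int_X(\gamma+dd^cu)^k\wedge\eta^{n-k}\le\int_X\gamma^k\wedge\eta^{n-k}.$$

*Proof.* Choose $A>0$ with $\gamma+A\omega\ge0$, so that $\gamma+dd^c(-At)\ge0$ on $\{t\ge T_0\}$. Let $v$ be a regularized maximum of $u$ and $-At-L$. For $L$ large, $v$ equals $u$ on any prescribed compact set, $\gamma_v:=\gamma+dd^cv$ is semipositive, and $|v|=O(1+t)$. It suffices to prove equality in the lemma with $v$ in place of $u$.

We use the Chern–Levine–Nirenberg argument. Put
$$m_j(T)=\int_{\{T\le t\le T+1\}}\gamma_v^j\wedge\omega^{n-j}.$$
Let $\chi=\chi_0(t-T)$, where $\chi_0\ge0$ is smooth, equals 1 on $[0,1]$, and has support in $[-1,2]$. Then $dd^c\chi$ is bounded independently of $T$. For $j\ge1$ and $T$ large,
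$$m_j(T)\le\int_X(\chi\gamma+v\,dd^c\chi)\wedge\gamma_v^{j-1}\wedge\omega^{n-j}\le O(T)\sum_{i=-1}^{1}m_{j-1}(T+i).$$
By induction, $m_j(T)=O(T^je^{-nT})$.

Now let $\chi_T=\chi_1(t-T)$, where $\chi_1$ is smooth and nonincreasing, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Then
$$\int_X\chi_T(\gamma_v^k-\gamma^k)\wedge\eta^{n-k}=\sum_{j=0}^{k-1}\int_Xv\,dd^c\chi_T\wedge\gamma_v^j\wedge\gamma^{k-1-j}\wedge\eta^{n-k}=O(T^ke^{-nT}).$$
Letting $T\to\infty$ gives the equality. $\square$

*Proof of Theorem 2.* Suppose that $F$ exists. Its level sets define a foliation with $q=m$ and $U=X$, whose normal bundle $N$ is obtained from $F^*T_M$. The form $\eta=F^*\omega_M$ descends to $X$. It is bounded and semipositive, and it is positive definite on $T_{\mathcal F}^\perp$.

Pulling back Chern–Weil forms from $M$, we represent the classes $a_j$ of §1 by bounded closed $(j,j)$-forms $A_j$, with $A_0=1$. Put
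$$\gamma=\omega+A_1,\qquad \varepsilon=\sum_{j=0}^{p+1}\frac{A_j\wedge\omega^{p+1-j}}{(p+1-j)!}.$$
By the coefficient of $z^{p+1}$ in (1), $\varepsilon=d\kappa$ for a smooth form $\kappa$. Forms of degree $>2q$ on $M$ vanish, so
$$\gamma^{p+1}\wedge\eta^{q-1}=\big(\omega^{p+1}+(p+1)A_1\wedge\omega^p\big)\wedge\eta^{q-1}=(p+1)!\ \varepsilon\wedge\eta^{q-1}.$$

Let a subscript $T$ denote restriction to $\Sigma\times\{T\}$, and measure forms on $\Sigma$ with the fixed metric $g_{T_0}$. By Cartan's formula, $\kappa_T$ differs by an exact form from
$$\kappa_{T_0}+\int_{T_0}^T(\iota_{\partial/\partial t}\,\varepsilon)_t\,dt=O(T).$$
The closed form $\eta_T$ is $O(e^{-T})$. Since $q\ge2$, Stokes' theorem gives
$$\int_X\gamma^{p+1}\wedge\eta^{q-1}=(p+1)!\,\lim_{T\to\infty}\int_\Sigma\kappa_T\wedge\eta_T^{q-1}=0.\tag{6}$$

The line bundle $\det N$ has two Hermitian metrics, one pulled back from $M$ and one induced from $T_X$. Let $J$ be the ratio of the first to the second. It is smooth and positive because $F$ is a submersion, and it is bounded because $\eta$ is. From $\det E=\ell^{q+1}\otimes\det N$ we obtain
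$$C_1=(q+1)\gamma+dd^c\log J .$$
By (2) we also have
$$C_1=\tfrac{\sqrt{-1}}{2\pi}\Big(\sum_{i=1}^p\theta^i\wedge\bar\theta^i+\sum_{i,\nu}\sigma_i^\nu\wedge\bar\sigma_i^\nu\Big)\ge0 .$$
Lemma 4 and (6) therefore force $C_1^{p+1}\wedge\eta^{q-1}\equiv0$.

By Proposition 2 with $s=1$, some $\sigma_i^\nu$ is nonzero on $T_{\mathcal F}^\perp$ at some point. There the common kernel of $\theta^1,\dots,\theta^p,\sigma_i^\nu$ is a $(q-1)$-plane on which $\eta$ is positive definite. Hence $C_1^{p+1}\wedge\eta^{q-1}>0$ at that point, a contradiction. $\square$

## §4 Existence of holomorphic submersions in dimensions two and three

**Theorem 3.** *(a) There is a holomorphic submersion from a smooth noncompact 2-ball quotient of finite volume to the Fermat quartic curve. In particular, there is a holomorphic submersion $B^2\to B^1$ equivariant with respect to a lattice.*

*(b) There is a holomorphic submersion from a smooth noncompact 3-ball quotient of finite volume to a smooth projective surface.*

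Both maps come from forgetting a point of a weighted configuration on $\mathbb P^1$. Such maps are well known; see Deraux [Der] for compact ball quotients and Stover [St] for noncompact ones. We choose the weights so that all critical points lie at the cusps.

We use the following theorem of Deligne and Mostow ([DM]; see also [Der, §2.1]). Let $\mu_1,\dots,\mu_{n+3}\in(0,1)$ be rational numbers with sum 2. Assume that $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $i\ne j$ and $\mu_i+\mu_j<1$. Let $Q_\mu$ be the complex manifold of $(n+3)$-tuples in $\mathbb P^1$, modulo $\mathrm{PGL}_2$, in which every set of coincident points has total weight $<1$. Then $Q_\mu=B^n/\Gamma_\mu$ for a lattice $\Gamma_\mu$. The quotient map $\pi:B^n\to Q_\mu$ is branched exactly along the divisors $\{x_i=x_j\}$, with orders $k_{ij}$. The lattice is non-uniform if some of the weights add up to 1.

We also need a local normal form. Suppose that a Galois branched covering between complex manifolds is branched, in a chart, only along coordinate hyperplanes $\{y_i=0\}$, with orders $k_i\ge1$. Upstairs the functions $t_i=y_i^{1/k_i}$ are locally holomorphic. They define a finite map unramified in codimension one, hence a coordinate system. The covering is thus locally given by $y_i=t_i^{k_i}$.

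*Proof of Theorem 3.* In each case we construct a holomorphic map $f:Q_\mu\to Y$ and a finite Galois covering $\rho:\widehat Y\to Y$, with $\widehat Y$ smooth and projective, such that

$(*)$ *near every point of $B^n$, $f\circ\pi=\rho\circ F$ for a holomorphic submersion $F$ into $\widehat Y$.*

This suffices. On a connected open set, two such lifts differ by a unique element of the Galois group $G$. As $B^n$ is simply connected, there is a global lift $F:B^n\to\widehat Y$, and it is equivariant for a homomorphism $\Gamma_\mu\to G$. It descends to the quotient of $B^n$ by a torsion-free subgroup of finite index in the kernel.

(a) Take $\mu=(\frac12,\frac12,\frac12,\frac14,\frac14)$. The first three points are always distinct, so we may write the configuration as $(0,1,\infty,x,y)$. Then
$$Q_\mu=\mathbb P^1\times\mathbb P^1-\{(0,0),(1,1),(\infty,\infty)\}.$$
The branch locus consists of the six lines $x=c$ and $y=c$, for $c\in\{0,1,\infty\}$, with order 4, and of the diagonal, with order 2. It has normal crossings in $Q_\mu$, because the three triple points have been removed.

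Let $f(x,y)=x$. By the normal form, $f\circ\pi$ is a submersion over $\mathbb P^1-\{0,1,\infty\}$. At every point above $0$, $1$ or $\infty$ it has the local form $(t_1,t_2)\mapsto t_1^4$. Let $\widehat Y=\{z_0^4+z_1^4=z_2^4\}\subset\mathbb P^2$ and $\rho=z_0^4/z_2^4$. This covering is Galois and is branched exactly over $0,1,\infty$, with order 4, so $(*)$ holds. Since $\widehat Y$ has genus 3, passing to universal coverings gives an equivariant submersion $B^2\to B^1$.

(b) Take six weights equal to $\frac13$. Then $Q_\mu$ parametrizes sextuples in which no three points coincide, and all $k_{ij}$ equal 3. Let $Y$ be the moduli space of quintuples in which no three points coincide, and let $f:Q_\mu\to Y$ forget $x_6$.

The surface $Y$ is $\mathbb P^2$ blown up at four general points. Its ten divisors $\{x_i=x_j\}$ are the exceptional curves and the proper transforms of the six lines joining the four points. Hirzebruch's Kummer covering of exponent 3 for these six lines [Hi] is a Galois covering $\rho:\widehat Y\to Y$ with $\widehat Y$ smooth. It is branched exactly along the ten curves, with order 3.

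Near a point of $Q_\mu$, fix three distinct points among $x_1,\dots,x_5$. The other two, together with $x_6$, are local coordinates, and $f$ is the projection onto the first two. The coincident pairs of the given configuration are disjoint, and each has a member $x_j$ which is not fixed. We choose $j=6$ if $x_6$ belongs to the pair. Replace that coordinate $x_j$ by its difference with the other member of the pair.

We obtain coordinates $(y_1,y_2,y_3)$ in which $f=(y_1,y_2)$ and all branch divisors are coordinate hyperplanes. For $i=1,2$, the coverings $\pi$ and $\rho$ have the same order $k_i\in\{1,3\}$ along $\{y_i=0\}$. By the normal form,
$$f\circ\pi(t_1,t_2,t_3)=(t_1^{k_1},t_2^{k_2})=\rho(t_1,t_2),$$
which is $(*)$. $\square$

**Remarks.**

1) Theorem 3(a) shows that $m\ge2$ is necessary in Theorem 2 and in Corollary 2. Theorem 3(b) shows that the bound $F^*\omega_M\le c\,\omega$ is necessary in Theorem 2, and that hyperbolicity is necessary in Corollary 2.

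2) Nonsingular foliations on ball quotients of finite volume thus exist for $(p,q)=(1,1)$ and $(1,2)$, and do not exist when $p\ge2$ and $q\ge3$. Our proof needs $r\ge2$ in Proposition 1 in order to stay below top degree, and this is possible exactly in that range. Among the cases left undecided is the existence of a holomorphic submersion $B^n\to B^1$, $n\ge3$, equivariant with respect to a non-uniform lattice.

## References

[BaB] Baily, W. L.; Borel, A. Compactification of arithmetic quotients of bounded symmetric domains, *Ann. Math.* **84** (1966), 442–528.

[BB] Baum, P.; Bott, R. Singularities of holomorphic foliations, *J. Differential Geom.* **7** (1972), 279–342.

[Bor] Borel, A. Density properties for certain subgroups of semi-simple groups without compact components, *Ann. Math.* **72** (1960), 179–188.

[Bot] Bott, R. On a topological obstruction to integrability, *Proc. Sympos. Pure Math.* **16** (1970), 127–131.

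[Br] Brunella, M. Feuilletages holomorphes sur les surfaces complexes compactes, *Ann. Sci. École Norm. Sup.* **30** (1997), 569–594.

[Der] Deraux, M. Forgetful maps between Deligne–Mostow ball quotients, *Geom. Dedicata* **150** (2011), 377–389.

[DM] Deligne, P.; Mostow, G. D. Monodromy of hypergeometric functions and non-lattice integral monodromy, *Publ. Math. IHÉS* **63** (1986), 5–89.

[Fe] Feder, S. Immersions and embeddings in complex projective spaces, *Topology* **4** (1965), 143–158.

[Fi] Finski, S. On characteristic forms of positive vector bundles, mixed discriminants and pushforward identities, arXiv:2009.13107.

[Go] Goldman, W. M. *Complex Hyperbolic Geometry*, Oxford University Press, 1999.

[Hi] Hirzebruch, F. Arrangements of lines and algebraic surfaces, in *Arithmetic and Geometry II*, Progr. Math. **36**, Birkhäuser, 1983, 113–140.

[KM] Koziarz, V.; Mok, N. Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations, *Amer. J. Math.* **132** (2010), 1347–1363. References are to arXiv:0804.2122.

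[Liu] Liu, K. Geometric height inequalities, *Math. Res. Lett.* **3** (1996), 693–702.

[Mok] Mok, N. Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume, in *Perspectives in Analysis, Geometry, and Topology*, Progr. Math. **296**, Birkhäuser, 2012, 331–354.

[St] Stover, M. Cusp and $b_1$ growth for ball quotients and maps onto $\mathbb Z$ with finitely generated kernel, arXiv:1506.06126.

[SY] Siu, Y.-T.; Yau, S.-T. Compactification of negatively curved complete Kähler manifolds of finite volume, in *Seminar on Differential Geometry*, Ann. of Math. Stud. **102**, Princeton University Press, 1982, 363–380.

[Wan] Wan, X. Positivity of Schur forms for strongly decomposably positive vector bundles, arXiv:2301.03950.
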